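\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\fJ}{\mathfrak J}

\begin{document}
\title{Behrend-type bounds in Roth's theorem for general forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if $F$ is a general form of degree $d\geq2$ in at least $(d-1)2^{d+2}+2$ variables with $F(1,\ldots,1)=0$, then any subset of $\{1,\ldots,N\}$ containing no zero of $F$ with distinct coordinates has density $O(\exp(-c(\log N)^{1/9}))$. For an open cone of such forms, the exponent $1/9$ cannot be replaced by any number larger than $1/2$. We also show that a large class of non-diagonal equations have $r$-colour Rado number $\exp(r^{1+o(1)})$.
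\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Which equations can be solved inside every dense set of integers, and how dense does the set need to be? For a form $F\in\Z[x_1,\ldots,x_s]$, let $\delta_F(N)$ be the largest density of a subset of $\{1,\ldots,N\}$ containing no zero of $F$ with distinct coordinates. For $\delta_F(N)$ to tend to $0$, the form must vanish at $\one=(1,\ldots,1)$, since otherwise the interval $[(1-c)N,N]$ contains no zero. Roth \cite{Roth} showed that for linear equations in three or more variables this is the only obstruction. In the linear case the shape of the bounds is now understood. For instance, if $F=x_1+x_2+x_3-3x_4$, then
\begin{equation}\label{linear}
\exp\left(-C(\log N)^{1/2}\right)\ll\delta_F(N)\ll\exp\left(-c(\log N)^{1/5}\right),
\end{equation}
by the construction of Behrend \cite{Behrend} and a theorem of Schoen and Sisask \cite{SS}. Kelley and Meka \cite{KM} obtained an upper bound of the same shape for three-term progressions.

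In higher degree, work has concentrated on forms with special structure. Browning and Prendiville \cite{BP} treated diagonal quadratic forms in at least five variables, obtaining
\begin{equation}\label{bp}
\delta_F(N)\ll(\log\log\log N)^{-c}.
\end{equation}
Chow \cite{Chow} treated diagonal forms of any degree, and Chapman and Chow \cite{CC} more general diagonal equations; see also \cite{CPV}. Keil \cite{Keil} and Zhao \cite{Zhao} dealt with non-diagonal quadratic forms which are invariant under translation by $\one$. On the colouring side, Chow, Lindqvist and Prendiville \cite{CLP} determined which diagonal forms in many variables are partition regular, and raised the problem of bounding the associated Rado numbers.

A typical form vanishing at $\one$ is neither diagonal nor translation invariant. If its zero set contains a suitable rational line through $\one$, then zeros can be found inside long arithmetic progressions, and bounds in Szemer\'edi's theorem, such as those announced in \cite{OAI}, apply. In general, however, there is not even a real line through $\one$. The purpose of this paper is to prove bounds of the shape \eqref{linear} for typical forms of every degree. The precise class is the following.

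\begin{defn}[Admissible form]\label{adm}
Let $F\in\Z[x_1,\ldots,x_s]$ be a form of degree $d\geq2$ with $F(\one)=0$. We call $F$ \emph{admissible} if its variables can be split into two blocks $x=(y,z)$ so that:
\begin{enumerate}[label=(\roman*)]
\item at least four of the integers $\lambda_i=\partial_iF(\one)$ are nonzero;
\item the matrix $(\partial_{y_i}\partial_{z_j}F(\one))$ has rank at least $5$;
\item the gradient of the form
$$\square F=F(y,z)-F(\tilde y,z)-F(y,\tilde z)+F(\tilde y,\tilde z)$$
vanishes on a subvariety of $\mathbb C^{2s}$ of codimension $R>(d-1)2^{d+2}$.
\end{enumerate}
\end{defn}

If $s\geq(d-1)2^{d+2}+2$, then these conditions hold on a non-empty Zariski open subset of the space of forms vanishing at $\one$ (Proposition \ref{generic}). This is about four times the number of variables in Birch's theorem \cite{Birch}. Our main result is as follows.

\begin{thm}\label{main}
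Let $F$ be admissible. There is $c=c(F)>0$ such that
$$\delta_F(N)\ll_F\exp\left(-c(\log N)^{1/9}\right).$$
\end{thm}

In particular, $F$ has zeros with distinct coordinates in every set of positive integers whose reciprocals have divergent sum, and hence in every set containing a positive proportion of the primes. The shape of the bound cannot be improved in general.

\begin{thm}\label{lower}
Let $F$ be a form with $F(\one)=0$ and $\partial_iF(\one)>0$ for $1\leq i<s$. There is $C=C(F)$ such that $\delta_F(N)\gg_F\exp(-C(\log N)^{1/2})$.
\end{thm}

These forms make up an open cone, so that for large $s$ most of them are admissible. Our method also applies to equations which do not vanish at $\one$. Let $\mathrm{Rado}_G(r)$ be the least $N$ such that every $r$-colouring of $\{1,\ldots,N\}$ has a monochromatic zero of $G$ with distinct coordinates.

\begin{thm}\label{rado}
Let $G(x,x')$ be an integral form such that $G(x,0)$ is admissible. Then
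$$\mathrm{Rado}_G(r)\leq\exp\left(Cr(\log 2r)^9\right).$$
If moreover $G(\one)\neq0$, then $\mathrm{Rado}_G(r)\geq e^{cr}$. Here $c,C>0$ depend only on $G$.
\end{thm}

To our knowledge, even the qualitative versions of Theorems \ref{main} and \ref{rado} do not appear in the literature in this generality. Diagonal and translation invariant forms are not admissible, so our results do not contain the ones quoted above. Nor does Theorem \ref{rado} cover forms which vanish only at $0$--$1$ vectors with few nonzero entries.

Our plan is to compare $F$ with its tangent form $L(x)=\sum\lambda_ix_i$. Suppose that all variables lie in an interval of relative length $\rho$ and in one reduced class modulo $V$. Then $F=0$ agrees with $L=0$ to precision $\rho^2$ and modulo $V^2$, and linear theory supplies approximate zeros. Two difficulties arise in making them exact.

The first is that the set may be irregular just below this precision. A density increment would replace $(\rho,V)$ by $(\rho^2,V^2)$, and repeated squaring is far too expensive. We instead maximize a high moment of the local density over a slowly growing family of partitions, and choose $\rho$ and $V$ only at the end. Irregularities at much finer scales are then smoothed out by the curvature of $F$. The combination of smoothing with pigeonholing over scales goes back to Bourgain \cite{Bourgain}. The use of off-diagonal rank to remove arbitrary weights is familiar from \cite{CM,Keil}.

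The second difficulty is that approximate zeros are rare, so that a great many primes can influence the count, and we cannot put them all into $V$. We therefore penalize each prime that enters the partition. At the remaining primes the set is then spread out enough for their total effect to be a small relative error. Spreadness conditions of a similar kind are central to \cite{GS,KM}.

\section{Notation and conventions}

We write $[N]=\{1,\ldots,\lfloor N\rfloor\}$ for real $N$, and $e(x)=e^{2\pi ix}$. Starred sums run over reduced residues, and $c_q(x)=\sum^*_{a\bmod q}e(ax/q)$. We write $q\mid M^\infty$ if every prime factor of $q$ divides $M$. The \emph{norm} of a kernel $\mathcal K(y,z)$ on a product of two probability spaces is the norm of the associated operator between $L^2$ spaces. It is multiplicative under tensor products, and
\begin{equation}\label{box}
\|\mathcal K\|^4\leq\E\,\mathcal K(y,z)\overline{\mathcal K(\tilde y,z)}\,\overline{\mathcal K(y,\tilde z)}\mathcal K(\tilde y,\tilde z).
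\end{equation}

Fix an integral form $G(x,x')$ in $s+s'$ variables, where $s'\geq0$, such that $F(x)=G(x,0)$ is admissible. The block $y$ has $m$ variables, and $L(x)=L_1(y)+L_2(z)$. Euler's identity gives $L(\one)=0$. Put $\lambda=\sum|\lambda_i|$, and let $\gamma$ be one of the nonzero $|\lambda_i|$. Fix
$$2<\kappa<\frac{R}{(d-1)2^{d+1}},\qquad K\geq\max\left\{s,\frac{6s}{\kappa-2}\right\}.$$
Both upper bounds will follow from the next statement.

\begin{prop}\label{count}
There is $C=C(G)$ with the following property. Let $0<\delta\leq1$, $\Lambda=\log(e/\delta)$ and $N\geq\exp(C\Lambda^9)$, and let $A\subseteq[N]$ satisfy $|A|\geq\delta N$. Then there is a positive integer $k\leq\exp(C\Lambda^9)$ such that, for every $x'\in(k\Z\cap[-N/k,N/k])^{s'}$, the equation $G(x,x')=0$ has at least $\exp(-C\Lambda^9)N^{s-d}$ solutions $x\in A^s$ whose coordinates are distinct and exceed $N/k$.
\end{prop}

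We may assume that $A\subseteq(N/2,N]$. Indeed, in general there is $N_1\in[\delta N/2,N]$ with $|A\cap(N_1/2,N_1]|\geq\delta N_1/4$, and it suffices to treat this subset and multiply the resulting $k$ by $\lceil2/\delta\rceil$.

We use small constants $\varepsilon_0,\eta>0$ and an integer $p_0\geq\max\{16,\gamma\}$, which are fixed in Lemma \ref{positive} in terms of $G$. We then put
$$B=\lceil\exp(C_0\Lambda^7)\rceil,\qquad D=B^3,$$
where $C_0$ is large in terms of $G$. Implied constants may depend on $G$, but they depend on $C_0$ only when this is indicated. The constant $C$ is chosen last. Thus every quantity of size $\exp(O_{C_0}(\Lambda^9))$ is smaller than any fixed power of $N$ that we need.

\section{The local densities}

\subsection{Construction of regular cells}
Put $X=N^{1/2}$. For $\xi\in\mathbb R$ and a class $b$ modulo $q$, define
$$f_q(\xi,b)=\frac qX\left|\{x\in A:x\equiv b\ (\mathrm{mod}\ q),\ N\xi\leq x<N\xi+X\}\right|.$$
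This is supported on $1/4<\xi\leq1$, is at most $2$ when $q\leq X$, and satisfies $\int\E_bf_q\,d\xi=|A|/N$. If $q\mid q'$, then $f_q$ is obtained by averaging $f_{q'}$. When $\Gamma$ is the product of an interval and a class modulo $q$, we write $f(\Gamma)$ for the mean of $f_q$ on $\Gamma$.

A \emph{level} is a pair $(j,\cS)$, where $j$ is a positive integer and $\cS$ is a finite set of primes containing all $p\leq p_0$. With it we associate
$$\sigma=D^{-2j},\qquad M=\prod_{p\in\cS}p^{e_p},$$
where $e_p$ is least with $p^{e_p}\geq D$. Every $q\mid M^\infty$ with $q\leq D$ divides $M$, and
\begin{equation}\label{smooth}
\sum_{q\mid M^\infty}q^{-1/4}\leq7^{|\cS|}.
\end{equation}
The \emph{cells} of this level are the products of an interval $(i\sigma,(i+1)\sigma]\subseteq(0,1]$, with $i\in\Z$, and a class modulo $M^{2j}$.

Let $\Gamma$ be a cell with $f(\Gamma)>0$, and let $(q,M)=1$. Cut the interval of $\Gamma$ into $D^2$ equal parts, and its class into classes modulo $M^{2j+1}q$. Let $h_{\Gamma,q}$ be the function on $\Gamma$ which equals $f(\Gamma')/f(\Gamma)$ on each resulting piece $\Gamma'$. We take its norms with respect to the uniform probability measure on $\Gamma$, for which it has mean $1$.

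\begin{defn}[Regular cell]
A cell $\Gamma$ is \emph{regular} if:
\begin{enumerate}[label=(\roman*)]
\item $f(\Gamma)\geq\delta/2$;
\item $\|h_{\Gamma,1}-1\|_2^2\leq8\eta$;
\item $\|h_{\Gamma,q}\|_K^K\leq q^3$ whenever $1<q\leq B$ and $(q,M)=1$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{regular}
There are a level $(j,\cS)$ with $j\ll\Lambda$ and $\prod_{p\in\cS}p\leq e^{O(\Lambda)}$, and a positive integer $g\leq e^{O(\Lambda)}$, such that a proportion at least $e^{-O(\Lambda)}$ of the cells are regular and have class $b$ satisfying $(b,M^{2j})=g$.
\end{lemma}

\begin{proof}
For each level, define
$$\Phi=\E_\Gamma f(\Gamma)^K,\qquad\Pi=(1+\eta)^j\prod_{p\in\cS,\ p>p_0}p.$$
Consider the finitely many levels with $\Pi\leq(8/\delta)^{2K}$. All of them satisfy the stated bounds on $j$ and $\cS$, and hence
\begin{equation}\label{size}
|\cS|\ll\Lambda,\qquad\sigma^{-1}M^{2j+1}B\leq\exp(O_{C_0}(\Lambda^9)).
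\end{equation}
In particular $\delta^K\leq\Phi\leq2^K$. Choose one of these levels for which $\Phi/\Pi$ is largest. Comparison with the smallest level gives $\Pi\leq2(2/\delta)^K$. Let $\mu$ be the probability measure on its cells proportional to $f(\Gamma)^K$. This is at most $(2/\delta)^K$ times the uniform measure.

Let $q\leq(4/\delta)^K$ be coprime to $M$. Increasing $j$ by $1$ and adding the prime factors of $q$ to $\cS$ multiplies $\Pi$ by at most $(1+\eta)q$, so the new level is among those considered. Since $q\leq D$, its cells refine the pieces used to define $h_{\Gamma,q}$. Jensen's inequality and maximality therefore give
\begin{equation}\label{energy}
\sum_\Gamma\mu(\Gamma)\|h_{\Gamma,q}\|_K^K\leq(1+\eta)q.
\end{equation}

We discard four sets of cells, each of $\mu$-measure at most $1/8$. The cells failing (i) have measure at most $2^{-K}$. Since $\|h_{\Gamma,1}\|_K\geq1$, the cells with $\|h_{\Gamma,1}\|_K^K>1+8\eta$ have measure at most $1/8$ by \eqref{energy}. The others satisfy (ii), because $\|h_{\Gamma,1}-1\|_2^2\leq\|h_{\Gamma,1}\|_K^2-1$. The cells failing (iii) for some $q\leq(4/\delta)^K$ have measure at most $\sum_{q>p_0}2q^{-2}\leq1/8$. For larger $q$, condition (iii) follows from (i), which gives $h_{\Gamma,q}\leq4/\delta$. Finally, by \eqref{smooth}, the cells with $(b,M^{2j})>Y$ have measure at most
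$$(2/\delta)^K\sum_{g\mid M^\infty,\ g>Y}g^{-1}\leq(2/\delta)^K7^{|\cS|}Y^{-3/4},$$
which is at most $1/8$ for some $Y=e^{O(\Lambda)}$.

The remaining cells form a proportion at least $(\delta/2)^K/2$ of all cells. We take $g$ to be the most popular value of $(b,M^{2j})$ among them.
\end{proof}

\subsection{Passing to a window}
Fix the level and the integer $g$ of Lemma \ref{regular}, and call the cells it provides \emph{selected}. As $C_0$ is large, we have $\gamma^2g\leq B$, and so $\gamma^2g\mid M$. Put
$$V=\gamma M^j,\qquad W=M^{2j}/g,\qquad U=WM.$$
Then
\begin{equation}\label{div}
M\mid V\mid W,\qquad V^2=\gamma^2gW,\qquad V^2\mid U\mid V^3.
\end{equation}

We use homogeneity to remove the common factor $g$. Let $A_*=\{x\in\Z:gx\in A\}$, $N_*=N/g$ and $X_*=X/g$. The local densities of $A_*$ formed with these parameters are $f^*_q(\xi,b)=f_{gq}(\xi,gb)$. From now on we divide the class of each selected cell by $g$, so that it becomes a reduced class modulo $W$. Then $f(\Gamma)$ is the mean of $f^*_W$ on $\Gamma$, and $h_{\Gamma,q}$ is obtained by averaging $f^*_{Uq}/f(\Gamma)$ over intervals of length $\sigma/D^2$. Each cell has measure $\varpi=\sigma/W$. Put
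$$H=\lfloor\varepsilon_0D^j\rfloor,\qquad H'=W/V,\qquad n=HH',\qquad\rho=H\sigma,$$
so that $\sigma\ll\rho^2\leq\varepsilon_0^2\sigma$, $\rho\leq1/D$ and $n\varpi=\rho/V$. A \emph{window} $(t,t+\rho]\times(b_0\bmod V)$, with $t\in\rho\Z$, consists of the $n$ cells
$$\Gamma(u,w)=(t+u\sigma,t+(u+1)\sigma]\times(b_0+Vw\bmod W),\qquad0\leq u<H,\quad0\leq w<H'.$$
By averaging, we can fix a window for which the set $\cI$ of pairs $(u,w)$ with $\Gamma(u,w)$ selected satisfies
\begin{equation}\label{dense}
|\cI|\geq e^{-O(\Lambda)}n.
\end{equation}
Necessarily $1/5\leq t\leq1$ and $(b_0,M)=1$.

We take $k=gV^3\lceil\rho^{-2}\rceil$, which is of acceptable size by \eqref{size}. Fix $x'$ as in Proposition \ref{count}, and set
$$P(x)=G(x,x'/g),\qquad\Psi(\xi)=N_*^{-d}P(N_*\xi)=G(\xi,x'/N).$$
Our task is to count zeros of $P$ in $A_*^s$. The polynomial $P$ has leading form $F$ and is congruent to $F$ modulo $V^3$. The coefficients of $\Psi-F$ are $O(\rho^2)$. Hence, for $\xi=t\one+O(\rho)$,
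\begin{equation}\label{taylor}
\begin{gathered}
\Psi(\xi)=t^{d-1}L(\xi)+O(\rho^2),\qquad\partial_i\Psi(\xi)=t^{d-1}\lambda_i+O(\rho),\\
\partial_i\partial_l\Psi(\xi)=t^{d-2}\partial_i\partial_lF(\one)+O(\rho).
\end{gathered}
\end{equation}

\section{Exponential sum estimates}

We need two kinds of bilinear estimate. The first is global, and comes from condition (iii) of Definition \ref{adm} through Birch's form of Weyl's inequality.

\begin{lemma}\label{weyl}
Let $J$ be an integer polynomial of degree $d\geq2$ in $l$ variables, and suppose that the gradient of its leading form vanishes on a variety of codimension $R$. Let $1\leq Z\leq T^{d-1}$. If there are no integers $1\leq q\leq Z$ and $a$ with $|q\alpha-a|\leq ZT^{-d}$, then
$$\sum_{v\in[T]^l}e(\alpha J(v))\ll T^{l+\varepsilon}Z^{-R/((d-1)2^{d-1})}.$$
The implied constant depends only on $\varepsilon>0$ and the leading form.
\end{lemma}

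\begin{proof}
See \cite[Lemmas 2.1--3.3 and 4.3]{Birch}. The argument there starts by differencing $d-1$ times, after which terms of degree less than $d$ contribute only a constant phase. The bound is therefore uniform in those terms.
\end{proof}

Put $Q=N_*^{1/10}$.

\begin{lemma}\label{circle}
The following hold, for some $c=c(G)>0$.
\begin{enumerate}[label=(\roman*)]
\item If $(a,q)=1$, then the kernel $e(aP(y,z)/q)$ on $(\Z/q\Z)^m\times(\Z/q\Z)^{s-m}$ has norm $O(q^{-\kappa})$.
\item Let $\nu_1:[N_*]^m\to[0,1]$ and $\nu_2:[N_*]^{s-m}\to[0,1]$, and let $S(\alpha)=\sum\nu_1(y)\nu_2(z)e(\alpha P(y,z))$. The sum of $\nu_1(y)\nu_2(z)$ over the zeros of $P$ with distinct coordinates is
$$N_*^{-d}\sum_{q\leq Q}\ \sideset{}{^*}\sum_{a\bmod q}\int_{-Q}^QS\left(\frac aq+\frac{\beta}{N_*^d}\right)d\beta+O(N_*^{s-d-c}).$$
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), with $q\geq2$, use \eqref{box} and apply Lemma \ref{weyl} to $\square P$ with $T=q$ and $Z=q/2$.

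For (ii), let $\mathfrak M(Z)$ be the set of $\alpha\in\mathbb R/\Z$ with $|q\alpha-a|\leq ZN_*^{-d}$ for some $q\leq Z$ and some $a$. It has measure $O(Z^2N_*^{-d})$, and by Dirichlet's theorem it is the whole circle when $Z=N_*^{d/2}$. Outside it, \eqref{box} and Lemma \ref{weyl} give $S(\alpha)\ll N_*^{s+\varepsilon}Z^{-\kappa}$. Summing over dyadic $Z$, we get
$$\int_{\alpha\notin\mathfrak M(Q)}|S(\alpha)|\,d\alpha\ll N_*^{s-d+\varepsilon}Q^{2-\kappa}.$$
The arcs in the statement are disjoint and cover $\mathfrak M(Q)$, so the formula holds for the sum over all zeros.

Now give each integer a label in $\{1,\ldots,s\}$, uniformly and independently. Apply this formula with $\nu_1$ and $\nu_2$ restricted by the conditions that $x_i$ has label $i$, and take expectations. A tuple survives with probability $s^{-s}$ if its coordinates are distinct, and never survives otherwise. We obtain the formula with both sides restricted to tuples with distinct coordinates. Removing this restriction from $S$ costs $O(Q^3N_*^{s-1-d})$.
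\end{proof}

The second kind of estimate is local to the window, and uses only directions along which $L_1$ and $L_2$ are constant. Restricting a bilinear form to a hyperplane on each side lowers its rank by at most $2$. So there are integer matrices $E,E'$, each with three columns, such that $L_1E=0$, $L_2E'=0$, and
$$\mathcal H=E^{\mathsf T}(\partial_{y_i}\partial_{z_l}F(\one))E'$$
is invertible. Put $\Delta=|\det\mathcal H|$. The next lemma is a case of H\"ormander's estimate \cite{Hormander}, and the one after it is an arithmetic analogue.

\begin{lemma}\label{real}
If $(y_0,z_0)=t\one+O(\rho)$, then the kernel $e(\beta\Psi(y_0+\rho E\theta,z_0+\rho E'\theta'))$ on $[0,1]^3\times[0,1]^3$ has norm $O((1+\rho^2|\beta|)^{-3/2})$.
\end{lemma}

\begin{proof}
Write the kernel as $e(\rho^2\beta\psi(\theta,\theta'))$. On $[-1,2]^6$, the derivatives of $\psi$ of order at least two are $O(1)$, and by \eqref{taylor} its mixed Hessian is $t^{d-2}\mathcal H+O(\rho)$. Thus $\theta'\mapsto\psi(\theta_1,\theta')-\psi(\theta_2,\theta')$ has gradient of size $\asymp|\theta_1-\theta_2|$, and higher derivatives $O(|\theta_1-\theta_2|)$. Let $\chi\geq0$ be a fixed smooth majorant of the indicator of $[0,1]^3$, supported in $(-1,2)^3$. Integrating by parts four times gives
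$$\int\chi(\theta')e\left(\rho^2\beta(\psi(\theta_1,\theta')-\psi(\theta_2,\theta'))\right)d\theta'\ll(1+\rho^2|\beta||\theta_1-\theta_2|)^{-4}.$$
By Schur's test, the square of the norm is $O((1+\rho^2|\beta|)^{-3})$.
\end{proof}

\begin{lemma}\label{padic}
Let $q\mid M^\infty$, $(a,q)=1$ and $q'=q/(q,V^2)$, and let $(y_0,z_0)\equiv b_0\one\pmod V$. Let $\theta,\theta'$ range over triples of residues modulo some multiple of $q$. Then the kernel $e(aP(y_0+VE\theta,z_0+VE'\theta')/q)$ has norm at most $(\Delta/q')^{3/2}$.
\end{lemma}

\begin{proof}
Expand $P$ about $(y_0,z_0)$. Terms which do not involve both $\theta$ and $\theta'$ have no effect on the norm. The others add up to $V^2\psi$, where
$$\psi(\theta,\theta')=b_0^{d-2}\theta^{\mathsf T}\mathcal H\theta'+V\psi_1(\theta,\theta')$$
for an integer polynomial $\psi_1$. We may therefore take the kernel to be $e(a'\psi/q')$ with $(a',q')=1$. By Schur's test, it suffices to prove that
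\begin{equation}\label{vanish}
\E_{\theta'}\,e\left(a'(\psi(\theta_1,\theta')-\psi(\theta_2,\theta'))/q'\right)=0\qquad\text{unless }q'\mid\Delta(\theta_1-\theta_2).
\end{equation}

Suppose that $p^l$ exactly divides $q'$ and does not divide the vector $\Delta(\theta_1-\theta_2)$. Let $v$ and $v'$ be the least $p$-adic valuations of the entries of $\theta_1-\theta_2$ and of $\mathcal H^{\mathsf T}(\theta_1-\theta_2)$. Then $v'\leq v+v_p(\Delta)<l$. Also $v_p(V)\geq e_p>v_p(\Delta)$, as $D>\Delta$. Hence
$$\psi(\theta_1,\theta')-\psi(\theta_2,\theta')=p^{v'}\left(\ell(\theta')+p\psi_2(\theta')\right),$$
where $\psi_2$ is an integer polynomial and $\ell$ is an integral linear form with a coefficient prime to $p$. By Hensel's lemma, the bracket permutes $\Z/p^{l-v'}\Z$ as a function of the corresponding variable. So the factor at $p$ of the average in \eqref{vanish} is zero.
\end{proof}

\section{From the tangent equation to the form}

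We now show that solutions of $L=0$ among the selected cells give rise, on average, to many zeros of $P$. We first express the count through the local densities (Lemma \ref{model}), then truncate it (Lemmas \ref{decay} and \ref{truncate}), and finally bound the truncation from below (Lemma \ref{positive}).

Let $\cT$ be the set of tuples $((u_i,w_i))_{i\leq s}\in\cI^s$ with $L(u)=L(w)=0$. For such a tuple write $\Gamma_i=\Gamma(u_i,w_i)$. Define
$$I(a/q,\beta)=\sum_{\cT}\int_{\Gamma_1\times\cdots\times\Gamma_s}e\left(\beta\Psi(\xi)+\frac{aP(b)}q\right)\prod_{i=1}^sf^*_{Wq}(\xi_i,b_i).$$
The integral is with respect to Lebesgue measure in $\xi$ and the uniform probability measure on $(\Z/Wq\Z)^s$ in $b$. It is unchanged if $Wq$ is replaced by any common multiple of $W$ and $q$. Put
$$\fJ=\sum_{q\leq Q}\ \sideset{}{^*}\sum_{a\bmod q}\int_{-Q}^QI(a/q,\beta)\,d\beta.$$

For $\tau\in\Z^2$, let $\mathcal Y_\tau$ be the union of the products of $m$ selected cells whose indices satisfy $(L_1(u),L_1(w))=\tau$. Define $\mathcal Z_\tau$ in the same way, using $s-m$ cells and the condition $(L_2(u),L_2(w))=-\tau$. The total domain of integration in $I$ is the disjoint union of the sets $\mathcal Y_\tau\times\mathcal Z_\tau$. Only $O(n)$ values of $\tau$ occur, since $\tau_1\ll H$ and $\tau_2\ll H'$. We write $I=\sum_\tau I_\tau$ accordingly.

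\begin{lemma}\label{model}
The number of zeros of $P$ in $A_*^s$ with distinct coordinates is at least $N_*^{s-d}(\fJ-O(nN_*^{-c}))$.
\end{lemma}

\begin{proof}
For $y\in A_*^m$, let $\nu_{1,\tau}(y)$ be the probability that $((y-X_*\vartheta)/N_*,\ y\bmod W)$ lies in $\mathcal Y_\tau$, where $\vartheta$ is uniform in $[0,1)^m$. Set $\nu_{1,\tau}=0$ off $A_*^m$, and define $\nu_{2,\tau}$ similarly. By disjointness, $\sum_\tau\nu_{1,\tau}(y)\nu_{2,\tau}(z)\leq1$.

Let $S_\tau$ be the sum in Lemma \ref{circle}(ii) with these weights. In $S_\tau(a/q+\beta N_*^{-d})$, replacing $\Psi(x/N_*)$ by $\Psi((x-X_*\vartheta)/N_*)$ changes each phase by $O(QN^{-1/2})$. By the definition of $f^*$, this gives
$$S_\tau(a/q+\beta N_*^{-d})=N_*^s\left(I_\tau(a/q,\beta)+O(QN^{-1/2})\right).$$
We apply Lemma \ref{circle}(ii) and sum over $\tau$, noting that $Q^4N^{-1/2}\leq N^{-1/10}$.
\end{proof}

\begin{lemma}\label{decay}
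Let $q=q_1q_2\leq Q$, where $q_1\mid M^\infty$ and $(q_2,M)=1$, and put $q'=q_1/(q_1,V^2)$. For $(a,q)=1$ and $\beta\in\mathbb R$,
$$I(a/q,\beta)\ll n^{s-1}\varpi^s(1+\rho^2|\beta|)^{-3/2}(q')^{-3/2}q_2^{-\kappa}.$$
\end{lemma}

\begin{proof}
Split $b$ into its components modulo $Wq_1$ and modulo $q_2$, and split $a/q$ likewise. Regard $I_\tau$ as an integral over all $(\xi,b)$, with the indicator of $\mathcal Y_\tau\times\mathcal Z_\tau$ in the integrand. We average this integral over the following translations:
\begin{itemize}
\item of $\xi$ by $(\rho E\theta,\rho E'\theta')$, with $\theta,\theta'\in[0,1]^3$;
\item of $b\bmod Wq_1$ by $(VE\vartheta,VE'\vartheta')$, with $\vartheta,\vartheta'\in(\Z/Wq_1\Z)^3$;
\item of $b\bmod q_2$ by an arbitrary vector.
\end{itemize}
Fix a base point $(\xi,b)$. The average over translations vanishes unless some translate lies in $\mathcal Y_\tau\times\mathcal Z_\tau$. Since $L_1E=0$ and $L_2E'=0$, this forces
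\begin{equation}\label{base}
\xi=t\one+O(\rho),\qquad L(\xi)\ll\sigma,\qquad b\equiv b_0\one\ (\mathrm{mod}\ V),\qquad L(b)\equiv0\ (\mathrm{mod}\ W).
\end{equation}
It also forces the $y$-components of the base point to satisfy
$$L_1(\xi_y-t\one)=\sigma\tau_1+O(\sigma),\qquad L_1(b_y-b_0\one)\equiv V\tau_2\pmod W.$$
As $\tau_2\ll W/V$, each base point contributes for only $O(1)$ values of $\tau$.

For such a base point, the average is a bilinear form in two bounded functions, one for each block. Its kernel is the tensor product of those in Lemmas \ref{real}, \ref{padic} and \ref{circle}(i). The average is therefore $O((1+\rho^2|\beta|)^{-3/2}(q')^{-3/2}q_2^{-\kappa})$. Finally, the set \eqref{base} has measure
$$\ll\rho^{s-1}\sigma\cdot V^{-s}/H'=n^{s-1}\varpi^s.\qedhere$$
\end{proof}

Let $\phi(x)=\max\{1-|x|,0\}$, so that $\widehat\phi(\beta)=(\sin(\pi\beta)/\pi\beta)^2$. Define
$$\fJ_0=\sum_{q_1\mid U}\ \sum_{\substack{q_2\leq B\\(q_2,M)=1}}\ \sideset{}{^*}\sum_{a\bmod q_1q_2}\int_{\mathbb R}\widehat\phi(\sigma\beta/B)\,I\left(\frac a{q_1q_2},\beta\right)d\beta.$$

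\begin{lemma}\label{truncate}
With $c_1=\min\{1/4,\kappa-2\}$, we have $|\fJ-\fJ_0|\leq e^{O(\Lambda)}B^{-c_1}(n\varpi)^{s-1}$.
\end{lemma}

\begin{proof}
By \eqref{size} we have $UB\leq Q$ and $B/\sigma\leq Q$. We sum the bound of Lemma \ref{decay}, treating its three factors separately.

At most $V^2q'$ reduced fractions $a_1/q_1$ modulo $1$ have a given value of $q'$. By \eqref{smooth}, the sum of $(q')^{-3/2}$ over all these fractions is at most $7^{|\cS|}V^2$. If $q_1\nmid U$, then $q'$ does not divide $U/V^2=M/\gamma^2g$, and so $q'\geq D/\gamma^2g\geq B$. Such fractions contribute at most $7^{|\cS|}V^2B^{-1/4}$.

The sum $\sum q_2^{1-\kappa}$ converges, and its tail beyond $B$ is $O(B^{2-\kappa})$.

The integral of $(1+\rho^2|\beta|)^{-3/2}$ is $O(\sigma^{-1})$. The cutoffs in $\beta$ used in $\fJ$ and $\fJ_0$ differ by $O(\min\{1,\sigma|\beta|/B\})$, and with this extra factor the integral is $O(\sigma^{-1}B^{-1/2})$.

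Altogether $\fJ-\fJ_0\ll7^{|\cS|}B^{-c_1}n^{s-1}\varpi^sV^2/\sigma$, and $V^2/\sigma=\gamma^2g/\varpi$ by \eqref{div}.
\end{proof}

\begin{lemma}\label{positive}
For a suitable choice of $\varepsilon_0$, $\eta$ and $p_0$, we have $\fJ_0\gg\delta^s|\cT|\varpi^{s-1}$.
\end{lemma}

\begin{proof}
In this proof, implied constants do not depend on $\eta$ or $p_0$. Put
$$\omega_\infty(\xi)=B\phi(B\Psi(\xi)/\sigma),\qquad\omega_M(b)=M\cdot1_{U\mid P(b)},\qquad\omega=\omega_\infty\omega_M.$$
Fourier inversion and the identity $\sum_{q_1\mid U}c_{q_1}(x)=U\cdot1_{U\mid x}$ give
$$\fJ_0=\varpi^{s-1}\sum_{\cT}f(\Gamma_1)\cdots f(\Gamma_s)\sum_{\substack{q\leq B\\(q,M)=1}}T_q,\qquad T_q=\E\left[\omega\,c_q(P(b))\prod_{i=1}^s\frac{f^*_{Uq}(\xi_i,b_i)}{f(\Gamma_i)}\right],$$
where the expectation is over $\Gamma_1\times\cdots\times\Gamma_s$. It suffices to show that $\sum_qT_q\gg1$ for each tuple in $\cT$. We first claim that
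\begin{equation}\label{marginal}
\E\,\omega\gg1,\qquad\E[\omega\mid\xi_i,b_i]\ll1\quad(1\leq i\leq s).
\end{equation}

For the real factor, write $\xi_i=t+\sigma(u_i+\zeta_i)$ with $0<\zeta_i\leq1$. Since $L(u)=0$, \eqref{taylor} gives
$$\Psi/\sigma=t^{d-1}L(\zeta)+O(\varepsilon_0^2),\qquad\partial(\Psi/\sigma)/\partial\zeta_l=t^{d-1}\lambda_l+O(\rho).$$
If $\lambda_l\neq0$, it follows that $\int_0^1\omega_\infty\,d\zeta_l\ll1$. Suppose in addition that the other coordinates of $\zeta$ are within $\varepsilon_0$ of $1/2$. Then $\Psi/\sigma=O(\varepsilon_0)$ at $\zeta_l=1/2$, because $L(\one)=0$. We fix $\varepsilon_0$ so small that $\Psi/\sigma$ then covers $[-1/B,1/B]$ as $\zeta_l$ varies. In this case $\int_0^1\omega_\infty\,d\zeta_l\gg1$, and hence $\E\,\omega_\infty\gg1$.

For the other factor, write $b=b^\circ+Wv$ with $b^\circ=b_0\one+Vw$, so that $v$ is uniform modulo $M$. Since $L(w)=0$, Taylor expansion gives $V^2\mid F(b^\circ)$. By \eqref{div}, the integer $F(b^\circ)/W$ is divisible by $\gamma$, and the condition $U\mid P(b)$ is equivalent to
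$$F(b^\circ)/W+b_0^{d-1}L(v)\equiv0\pmod M.$$
This linear congruence is soluble, as $(b_0,M)=1$ and $\gamma$ is one of the $|\lambda_l|$. Hence $\E\,\omega_M\geq1$. If $\lambda_l\neq0$, then the mean of $\omega_M$ over $v_l$ alone is at most $|\lambda_l|$. For each $i$ there is $l\neq i$ with $\lambda_l\neq0$, so \eqref{marginal} follows.

Let $T_q'$ be defined like $T_q$, with $h_{\Gamma_i,q}$ in place of $f^*_{Uq}/f(\Gamma_i)$. This change amounts to replacing $\omega_\infty$ by its averages over cubes of side $D^{-2}$ in $\zeta$. The function $\omega_\infty$ is $O(B^2)$-Lipschitz in $\zeta$, and $|c_q|\leq q$, so
$$\sum_q|T_q-T_q'|\ll B^4D^{-2}\delta^{-s}=B^{-2}\delta^{-s}.$$
This is negligible when $C_0$ is large.

By regularity and Chebyshev's inequality, $h_{\Gamma_i,1}<1/2$ on a proportion at most $32\eta$ of $\Gamma_i$. Thus \eqref{marginal} gives $T_1'\geq2^{-s}(\E\,\omega-O(\eta))\gg1$, on fixing $\eta$ small enough.

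Now let $q>1$, so that $q>p_0$. Let $\tilde h_i$ be the root mean square of $h_{\Gamma_i,q}$ over $b_i\bmod q$, with $\xi_i$ and $b_i\bmod U$ fixed. We apply Lemma \ref{circle}(i) to each term of $c_q$, and then use H\"older's inequality and \eqref{marginal}. This gives
$$T_q'\ll q^{1-\kappa}\,\E\Big[\omega\prod_i\tilde h_i\Big]\leq q^{1-\kappa}\prod_i\E\big[\omega\tilde h_i^s\big]^{1/s}\ll q^{1-\kappa}\prod_i\|h_{\Gamma_i,q}\|_K.$$
By regularity and the choice of $K$, the last expression is at most $q^{1-\kappa+3s/K}\leq q^{-\kappa/2}$. The terms with $q>1$ therefore total $O(p_0^{1-\kappa/2})$, which is at most $T_1'/2$ for large $p_0$.
\end{proof}

\section{Linear counting bounds and end of the proofs}

The combinatorial input is a theorem of Ko\'sciuszko, which builds on \cite{SS}.

\begin{lemma}\label{kos}
Let $l\geq4$, and let $a_1,\ldots,a_l$ be nonzero integers with sum $0$. Every subset of $\{1,\ldots,T\}$ of density $\alpha$ contains at least $\exp(-C\log^7(2/\alpha))T^{l-1}$ solutions to $a_1x_1+\cdots+a_lx_l=0$, where $C$ depends only on the equation.
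\end{lemma}

\begin{proof}
This is \cite[Theorem 3]{Kos}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
The map $(u,w)\mapsto1+u+\lambda Hw$ embeds $\cI$ in $[\lambda n]$, with density at least $e^{-O(\Lambda)}$ by \eqref{dense}. Since $|L(u)|<\lambda H$ for $u\in[0,H)^s$, the solutions of $L=0$ in the image correspond exactly to $\cT$. We apply Lemma \ref{kos} to the variables with $\lambda_i\neq0$ and choose the others freely. This gives $|\cT|\geq\exp(-O(\Lambda^7))n^{s-1}$, and so by Lemma \ref{positive}
$$\fJ_0\geq\exp(-O(\Lambda^7))(n\varpi)^{s-1}.$$
The implied constants here and in Lemma \ref{truncate} do not depend on $C_0$. We can therefore fix $C_0$ so large that $\fJ\geq\fJ_0/2$. By \eqref{size}, both $n$ and $\fJ^{-1}$ are at most $\exp(O_{C_0}(\Lambda^9))$, so the error in Lemma \ref{model} is negligible for large $C$.

Thus $P$ has at least $\exp(-C\Lambda^9)N^{s-d}$ zeros in $A_*^s$ with distinct coordinates. Multiplying them by $g$ gives solutions of $G(x,x')=0$ in $A^s$, and their coordinates exceed $N/2\geq N/k$.
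\end{proof}

Theorem \ref{main} follows from the case $s'=0$, which shows that a set of density $\delta$ without the required zeros has $\log N<C\log^9(e/\delta)$. For the colouring theorem we eliminate one colour at a time on homogeneous progressions, in the manner of \cite{CLP,CS}.

\begin{proof}[Proof of Theorem \ref{rado}]
If $s'=0$, apply Theorem \ref{main} to the largest colour class. Otherwise take $\delta=1/2r$ and $Y=\exp(C\Lambda^9)$ in Proposition \ref{count}, enlarging $C$ so that $Y\geq2rs'+2$. Suppose that $N\geq Y^{2r+1}$, and that some $r$-colouring of $[N]$ has no monochromatic zero with distinct coordinates.

We construct, for $0\leq i\leq r$, a progression $k_i\cdot[N_i]\subseteq[N]$ with $N_i\geq NY^{-2i}$, on which some $i$ of the colours each occur fewer than $s'$ times. Start with $[N]$. Given the $i$-th progression, with $i<r$, one of the other colours occupies a set $k_i\cdot A$, where $A\subseteq[N_i]$ and $|A|\geq N_i/2r$. Let $k\leq Y$ be given by Proposition \ref{count}. If $A$ had $s'$ elements in $k\cdot[N_i/k^2]$, we could use them as the coordinates of $x'$, and by homogeneity we would obtain a forbidden zero. So we may take $k_{i+1}=k_ik$ and $N_{i+1}=N_i/k^2$.

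The last progression has fewer than $rs'$ elements, which contradicts $N_r\geq Y$. This proves the upper bound.

If $G(\one)\neq0$, then there is $c>0$ such that the largest and smallest coordinates of any positive zero have ratio at least $e^c$. Colouring each $x<e^{cr}$ by $\lfloor c^{-1}\log x\rfloor$ proves the lower bound.
\end{proof}

For Theorem \ref{lower} we impose Behrend's structure at a sequence of scales, each the square of the one before.

\begin{proof}[Proof of Theorem \ref{lower}]
Define $L$ and $\lambda$ as before. The equation $L=0$ expresses $x_s$ as a weighted mean of the other variables. So, for $T\geq2$, Behrend's construction \cite{Behrend} (see also \cite{Ruzsa}) gives a subset of $[T]$ of density $\exp(-O(\sqrt{\log T}))$ in which $L=0$ has only constant solutions. Let $\mathcal B_i$ be such a set for $T_i=2^{2^i}$.

By Taylor expansion about $x_1\one$, there is $C_1\geq1$ such that every zero $x\in[N/2,N]^s$ of $F$ satisfies
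$$|L(x)|\leq C_1\operatorname{diam}(x)^2/N,\qquad\text{where }\operatorname{diam}(x)=\max|x_l-x_{l'}|.$$
Put $\ell_i=N/C_1T_i$, so that $\ell_{i+1}=C_1\ell_i^2/N=\ell_i/T_i$. For real shifts $\theta_i$, define the periodic sets
$$\Omega_i=\theta_i+\ell_{i+1}\big((\lambda+2)(\mathcal B_i+3T_i\Z)+[0,1)\big).$$

Suppose that $x$ is a zero as above, with coordinates in $\Omega_i$ and with $\operatorname{diam}(x)\leq\ell_i$. Write $x=\theta_i\one+\ell_{i+1}((\lambda+2)u+\zeta)$ accordingly. From $|L(x)|\leq\ell_{i+1}$ we get $(\lambda+2)|L(u)|\leq\lambda+1$, so $L(u)=0$. Also $\operatorname{diam}(u)\leq T_i$, so the coordinates of $u$ lie in a single translate of $\mathcal B_i$. Hence $u$ is constant, and $\operatorname{diam}(x)<\ell_{i+1}$.

Let $J\geq0$ be least with $T_{J+1}\geq N$, and put $A=\Z\cap[N-\ell_0,N]\cap\Omega_0\cap\cdots\cap\Omega_J$. By induction, every zero in $A^s$ has diameter less than $\ell_{J+1}\leq1$, and so is constant. If the shifts are independent and uniform modulo the periods, then
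$$\E|A|\gg N\prod_{i=0}^J\exp(-O(2^{i/2}))\gg N\exp(-O(\sqrt{\log N})).\qedhere$$
\end{proof}

It remains to justify the claim that general forms are admissible.

\begin{prop}\label{generic}
If $d\geq2$ and $s\geq(d-1)2^{d+2}+2$, then the conditions of Definition \ref{adm} hold on a non-empty Zariski open subset of the space of forms of degree $d$ in $s$ variables vanishing at $\one$.
\end{prop}

\begin{proof}
Fix a splitting with $m=\lfloor s/2\rfloor$. Conditions (i) and (ii) are open. So is (iii), because the dimension of a cone cut out by forms of fixed degree is upper semicontinuous in their coefficients. It therefore suffices to give one example, and we take
$$F=\sum_{i=1}^my_i^{d-1}(z_i-y_i),\qquad\square F=\sum_{i=1}^m(y_i^{d-1}-\tilde y_i^{d-1})(z_i-\tilde z_i).$$
At $\one$, the gradient of $F$ has $2m$ nonzero entries and the mixed Hessian has rank $m\geq9$. The gradient of each summand of $\square F$ vanishes in codimension $2$ in its own four variables. Hence $R=2m>(d-1)2^{d+2}$.
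\end{proof}

\end{document}
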